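\documentclass[12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{ques}{Question}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\A{\mathcal A}
\def\F{\mathcal F}
\def\J{\mathcal J}
\def\KK{\mathcal K}
\def\LL{\mathcal L}
\def\X{\mathcal X}
\def\ZZ{\mathcal Z}
\def\HK{\interleave}
\def\a{\alpha}
\def\ep{\epsilon}
\def\w{\omega}
\def\G{\Gamma}

\begin{document}
\title[Pointwise convergence of multiple ergodic averages]{Pointwise convergence of multiple ergodic averages and of averages without commutativity}
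\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that for every measure-preserving system $(X,\X,\mu,T)$, all $c_1,\dots,c_m\in\Z$ and all $f_1,\dots,f_m\in L^\infty(X,\mu)$, the averages
$$\frac1N\sum_{n=1}^N f_1(T^{c_1n}x)\cdots f_m(T^{c_mn}x)$$
converge almost everywhere. This was known for $m\le3$, and for special classes such as distal or mixing systems.

As an application, we consider the same averages with an additional factor $g_1(S^{p_1(n)}x)\cdots g_d(S^{p_d(n)}x)$, where $T$ has zero entropy, $\deg p_j\ge2$, and $S$ need not commute with $T$. Huang, Shao and Ye showed that these converge in $L^2$. We show that they converge almost everywhere along every sequence of lengths along which the polynomial averages of $S$ alone do. This contains their theorem. It gives almost everywhere convergence along all lengths when, for instance, $S$ is a K-system, a nilsystem, or a product of the two.
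\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We write $[n]=\{1,\dots,n\}$, and $\E_{n\in I}$ or $\E_I$ for the average over a finite set $I$. Intervals are intervals of integers unless the context indicates otherwise. A polynomial is {\em integral} if it maps $\Z$ to $\Z$. A {\em measure-preserving system} (m.p.s.) is a Lebesgue probability space $(X,\X,\mu)$ with an invertible measure preserving map. Ergodicity is assumed only where stated.

\subsection{Averages without commutativity}\
\medskip

Let $T$ and $S$ be invertible measure preserving maps of $(X,\X,\mu)$, where $T$ has zero entropy. Let $c_i\in\Z$, and let $p_j$ be integral polynomials of degree at least $2$. For bounded functions $f_i,g_j$ consider
\begin{equation}\label{mixed}
\frac1N\sum_{n=1}^N f_1(T^{c_1n}x)\cdots f_m(T^{c_mn}x)\cdot g_1(S^{p_1(n)}x)\cdots g_d(S^{p_d(n)}x).
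\end{equation}
Frantzikinakis and Host \cite{FH} proved $L^2$ convergence for $m=d=1$, and showed that the entropy assumption is needed. Huang, Shao and Ye \cite{HSY} proved $L^2$ convergence for all $m,d$ when $T$ and $S$ are ergodic. Xiao \cite{Xiao} treated $m=2$ with commuting maps $S_j$ and polynomials of distinct degrees. Linear polynomials $p_j$ cannot be allowed \cite{Austin,HSY24}.

For $m=d=1$, almost everywhere convergence was reduced in \cite{FH} to that of polynomial averages for $S$. For general $m$ and $d$, it was derived in \cite[Section 7]{HSY} from two conjectures. Conjecture 1 there asserts almost everywhere convergence of all polynomial multiple averages. Conjecture 2 asserts that the averages
\begin{equation}\label{linear}
\frac1N\sum_{n=1}^N \psi(n)f_1(T^{c_1n}x)\cdots f_m(T^{c_mn}x)
\end{equation}
converge for all nilsequences $\psi$ on one set of full measure.

\subsection{Pointwise convergence of multiple averages}\
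\medskip

For $\psi=1$ the averages \eqref{linear} are those of Furstenberg. They converge in $L^2$ by the work of Host and Kra \cite{HK05} and Ziegler \cite{Z}. Almost everywhere convergence was proved by Bourgain \cite{B90} for $m=2$. For all $m$, it was proved for K-systems \cite{DL}, for certain weakly mixing systems \cite{Assani,GHSY}, and for distal systems \cite{HSY19}. Recent preprints of OpenAI \cite{O1,O2} prove it for mixing systems and all $m$, and for arbitrary systems when $m=3$. Polynomials of distinct degrees are treated in \cite{KMT,KMPWW}, and norm-variation estimates in \cite{DDRST}.

\subsection{Main results}\
\medskip

Our first result has no restriction on the system or on the number of terms.

\begin{itemize}
\item[$\blacklozenge$] For every m.p.s., all $c_i\in\Z$ and all $f_i\in L^\infty(X,\mu)$, there is a set of full measure on which \eqref{linear} converges for every nilsequence $\psi$ (Theorem \ref{thm-linear}).
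\end{itemize}

This proves Conjecture 2 of \cite{HSY} and the linear case of Conjecture 1. We apply it to \eqref{mixed}. Call an increasing sequence of lengths {\em good} if the multiple averages of $S$ along the polynomials $p_j(n+h)$, $h\ge0$, converge almost everywhere along it (Definition \ref{de-good}). This notion does not involve $T$.

\begin{itemize}
\item[$\blacktriangledown$] The averages \eqref{mixed} converge almost everywhere along every good sequence, and the limit does not depend on the sequence (Theorem \ref{thm-mixed}).
\item[$\blacktriangledown$] Every increasing sequence has a good subsequence. Hence the $L^2$ theorem of \cite{HSY} follows, without ergodicity (Corollary \ref{cor}(1)).
\item[$\blacktriangledown$] For a given $S$, the averages \eqref{mixed} always converge almost everywhere if and only if they do so when $T$ is absent. This is the case if the Pinsker factor of $S$ is its $\infty$-step pro-nilfactor (Corollary \ref{cor}(2),(3)).
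\end{itemize}

We do not prove almost everywhere convergence of \eqref{mixed} along all lengths for an arbitrary $S$. What remains is a question about nonlinear averages of $S$ alone; see Section \ref{sec-ques}.

\subsection{The method}\
\medskip

Consider the averages at the points of a grid $[H]^r$, arranged so that each factor is constant in one direction. Then $H^r$ averages are built from $O(H^{r-1})$ functions, and we show that the scales at which they change cannot be spread out along all lines of the grid (Theorem \ref{thm-cyl}). The estimate loses only a power of the logarithm of the number of scales.

We use it twice. With a coarse grid, it shows that averages of structured functions are described by few scales. With a fine grid, it gives a maximal inequality for uniform functions over few scales. An induction combining the two removes the dependence on the number of scales.

Several ideas are borrowed. Factors are eliminated as in the norm convergence proofs of Tao \cite{Tao08} and Walsh \cite{W}, by a greedy approximation in the manner of Frieze and Kannan \cite{FK}. Lemma \ref{lem-pin} is a version, at randomly selected times, of the pinning lemma \cite{Mon,RT}, and is related to the entropy form of the regularity lemma \cite{Tao06}. The grid count was suggested by the argument of Katz and Trevisan \cite{KT} for locally decodable codes. Playing a power gain from uniformity against a logarithmic loss of Rademacher--Menshov type goes back to Bourgain \cite{B90}. The passage to nilsequence weights is due to Zorin-Kranich \cite{ZK} and Xiao \cite{Xiao}, and the entropy argument in Section \ref{sec-conv} follows \cite{FH,HSY}. The results of \cite{O1,O2} are not used.

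\subsection{Organization of the paper}

Section \ref{sec-pre} collects the quoted results and two martingale lemmas. Section \ref{sec-cyl} proves the estimate on grids, and Section \ref{sec-two} gives its two applications. The maximal inequality is proved in Section \ref{sec-max} and the convergence theorems in Section \ref{sec-conv}. Section \ref{sec-ques} states two questions.

\section{Preliminaries}\label{sec-pre}

\subsection{Nilfactors and nilsequences}\
\medskip

We refer to \cite{HK05,HK18} for the seminorms $\HK\cdot\HK_k$, the factors $\ZZ_k$, and $\ZZ_\infty=\bigvee_k\ZZ_k$. One has $\HK f\HK_{k+1}=0$ if and only if $\E(f|\ZZ_k)=0$. For an ergodic system and real $f$,
\begin{equation}\label{seminorm}
\HK f\HK_{k+1}^{2^{k+1}}=\lim_{H\to\infty}\E_{h\in[-H,H]^k}\Big|\int\prod_{\ep\in\{0,1\}^k}f\circ T^{\ep\cdot h}\,d\mu\Big|^2 .
\end{equation}
Nilsequences form an algebra, have Ces\`aro limits, and remain nilsequences when an integral polynomial is substituted for the variable \cite{HK18}.

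\begin{thm}\cite[Proposition 3.1]{CFH}\label{thm-CFH}
A bounded $\ZZ_\infty$-measurable function $f$ is an $L^2$ limit of functions $\tilde f$ such that $\|\tilde f\|_\infty\le\|f\|_\infty$ and $(\tilde f(T^nx))_n$ is a nilsequence for a.e.\ $x$.
\end{thm}

\begin{thm}\cite{ZK,Xiao}\label{thm-weights}
Fix a m.p.s.\ and distinct non-zero integers $c_1,\dots,c_m$. Suppose that \eqref{linear} with $\psi=1$ converges almost everywhere for all bounded $f_i$. Then for all bounded $f_i$ there is a set of full measure on which \eqref{linear} converges for every nilsequence $\psi$.
\end{thm}

\subsection{Polynomial averages}

\begin{thm}\cite{HK05b,L}\label{thm-L}
For integral polynomials $p_j$ and bounded $g_j$, the averages $\E_{n\in[N]}\prod_jg_j\circ S^{p_j(n)}$ converge in $L^2$. The limit is $0$ if $\E(g_1|\ZZ_\infty)=0$ and the polynomials $p_1$ and $p_1-p_j$ $(j\ne1)$ are non-constant.
\end{thm}

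\begin{thm}\cite{B89}\label{thm-B}
For a non-constant integral polynomial $p$, the maximal operator $g\mapsto\sup_N\E_{n\in[N]}|g\circ S^{p(n)}|$ is bounded on $L^2$.
\end{thm}

Consequently, almost everywhere convergence of $\E_{n\in[N]}a_n(x)\prod_jg_j(S^{p_j(n)}x)$ along a given sequence of lengths, for a bounded weight $a_n(x)$, is preserved under uniformly bounded $L^2$ limits of the $g_j$.

\subsection{The Pinsker factor}

\begin{thm}\cite{DL}\label{thm-DL}
If all polynomial multiple averages of bounded functions converge almost everywhere on the Pinsker factor of a m.p.s., then they do so on the whole system.
\end{thm}

The following standard fact combines \cite[Lemma 18.7]{Gl} with a lemma of Thouvenot; see \cite[Section 2.4]{FH}.

\begin{lem}\label{lem-Pinsker}
Let $(a_n,b_n)_{n\in\Z}$ be a bounded real stationary process such that $(a_n)$ has zero entropy. If $\E(b_0\,|\,b_h,\ h\ge H)=0$ for some $H$, then $b_0$ is orthogonal to the Pinsker factor of $(b_n)$, and $\E(a_0b_0)=0$.
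\end{lem}

\subsection{Two martingale lemmas}

\begin{lem}\label{lem-Doob}
If $\xi$ takes at most $2^K$ values and $(\mathcal H_t)$ is a finite filtration, then $\E\sum_a\max_t\PP(\xi=a|\mathcal H_t)\le1+K$.
\end{lem}

\begin{proof}
Put $\pi_a=\PP(\xi=a)$. By Doob's inequality the $a$-th term has mean at most $\int_0^1\min(1,\pi_a/u)\,du=\pi_a(1-\log\pi_a)$. Now sum over $a$.
\end{proof}

Let $\w$ be uniform in a finite interval $D_1$. Let $D_1\supseteq\dots\supseteq D_J$ be the cells containing $\w$ in successively finer partitions of $D_1$. Let $b:D_1\to[-1,1]$, $0<\theta\le1$ and $n_0=\lceil2/\theta\rceil$.

A {\em $\theta$-greedy process for $b$} maintains a function $\varrho$, initially $b$. At each time $t\in[J]$ it may perform several {\em updates}, each of which changes $\varrho$ and lowers $\E_{D_t}\varrho^2$ by at least $\theta$. Its decisions at time $t$ depend only on $D_t$ and on variables independent of $\w$. After every $n_0$-th update, $\varrho$ is reset to $b$.

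\begin{lem}\label{lem-greedy}
The total number $U$ of updates satisfies $\PP(U\ge nn_0)\le2^{-n}$ for all $n\ge0$.
\end{lem}

\begin{proof}
Add to $\E_{D_t}\varrho^2$ the product of $\theta$ and the number of updates since the last reset. Until the next reset, this is a non-negative supermartingale along the successive refinements and updates, and it starts at a value at most $1$. It must reach $\theta n_0\ge2$ for the next reset to occur. This has conditional probability at most $1/2$.
\end{proof}

\section{Cylinder averages}\label{sec-cyl}

\subsection{The statement}\
\medskip

Fix $k,r,q\in\N$ and put $N_j=q2^j$ for $j\ge0$. Let $T_1,\dots,T_k$ be commuting permutations of a finite set $X$, and let $Z=Z_1\times\dots\times Z_r$ be a product of finite sets. These sets carry their uniform measures. For $\G\subseteq[r]$ we write $z_\G=(z_l)_{l\in\G}\in Z_\G$, and we put $\hat d=[r]\setminus\{d\}$. In this section $C$ denotes constants depending only on $k$ and $r$.

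\begin{de}
Let $\Sigma\subseteq[k]\times[r]$ and $K\ge2$. A {\em cylinder average} of pattern $\Sigma$ and complexity $K$ is a family
$$B_j(x,z)=\E_{n\in[N_j]}\prod_{(i,d)\in\Sigma}\phi_{i,d}\big(\a_d(x,z_{\hat d}),z_{\hat d}\,;\,T_i^nx\big),$$
where each $\a_d$ takes values in a set of at most $2^K$ {\em labels}, and the $\phi_{i,d}$ are functions with values in $[-1,1]$.

For maps $\tau_1,\tau_2:X\times Z\to\Z_{\ge0}$, let $W(x,z)$ be the closed interval with endpoints $\tau_1(x,z)$ and $\tau_2(x,z)$ if these differ, and the empty set otherwise. The pair is {\em $\sigma$-spread} if
$$\PP_{z_d}\big(j\in W(x,z)\big)\le\sigma\qquad\text{for all }j,\ d,\ x,\ z_{\hat d}.$$
\end{de}

\begin{thm}\label{thm-cyl}
There is $\gamma=\gamma(k,r)\in(0,1]$ with the following property. Let $B$ be a cylinder average of complexity $K$. Let $\tau_1,\tau_2$ be a $\sigma$-spread pair with values in a set $\J$ of size at most $2^K$. Then
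$$\E_{x,z}|B_{\tau_1}(x,z)-B_{\tau_2}(x,z)|\le CK^C\sigma^\gamma .$$
\end{thm}

\begin{rem}\label{rem-Z}
Suppose instead that $X=\Z$ and $T_ix=x+c_i$. Suppose also that $\tau_1=\tau_2$ unless $x$ lies in an interval $I$ with $|I|\ge N_j$ for all $j\in\J$. Only an interval of length $O(|I|)$ is involved, and it can be identified with a cyclic group. Hence $\sum_x\E_z|B_{\tau_1}-B_{\tau_2}|\le CK^C\sigma^\gamma|I|$, where $C$ may now depend on the $c_i$.
\end{rem}

Our applications have constant labels, but labels appear in the induction. They depend arbitrarily on $x$, which interferes with the martingale argument. The next lemma deals with this.

\subsection{A pinning lemma}\
\medskip

Let $\Omega$ be a finite probability space with a filtration $\F_1\subseteq\dots\subseteq\F_J$. For maps $\xi,\chi$ on $\Omega\times Z$ we write $p_t(a|\chi)=\PP(\xi=a|\F_t,\chi)$, computed in $\Omega$ with $z$ fixed. We regard this as a function of the atom of $\F_t$ and the value of $\chi$, equal to $0$ where undefined. Its value at $a=\xi$ is written $p_t(\xi|\chi)$.

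\begin{lem}\label{lem-pin}
Let $K\ge2$, $0<\ep\le1/2$ and $d\in[r]$. For $e\in[r]$ let $\a_e$ map $\Omega\times Z_{\hat e}$ to a set of size at most $2^K$. Let $t_1,t_2:\Omega\times Z\to[J]$ be arbitrary. Then there are $1\le L\le(K/\ep)^C$ and
\begin{enumerate}
\item for each $\G\subsetneq[r]$, a map $\xi_\G$ from $\Omega\times Z_\G$ to a set of size at most $2^L$, with $\xi_{\hat e}=\a_e$;
\item for each $\G\subsetneq[r]$ containing $d$, non-negative $\F_t$-measurable functions $\kappa_{\G,t}\big(a\,|\,z_\G,(a_{\G'})_{\G'\subsetneq\G}\big)$ on $\Omega$, non-decreasing in $t$, whose sum over $a$ is at most $1$,
\end{enumerate}
such that the following holds. Put $\xi^+=(\xi_\G)_{\G\ni d}$ and $\xi^-=(\xi_\G)_{\G\not\ni d}$. With probability at least $1-\ep$ in $\Omega\times Z$, for both $t=t_1$ and $t=t_2$,
\begin{equation}\label{dom}
p_t(\xi^+|\xi^-)\le L\prod_{\G\ni d}\kappa_{\G,t}\big(\xi_\G\,|\,z_\G,(\xi_{\G'})_{\G'\subsetneq\G}\big).
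\end{equation}
\end{lem}

\begin{proof}
{\em Step 1. The maps $\xi_\G$.} Let $C_0$ be large in terms of $r$. Define $K_{r-1},P_{r-2},K_{r-2},\dots,P_0,K_0$, in this order, by
$$K_s=rK(1+P_s+\dots+P_{r-2})^r,\qquad P_s=\lceil(C_0K_{s+1}/\ep)^2\rceil .$$
For $0\le s\le r-2$ choose $m_s\in\{0,\dots,P_s-1\}$ and $Y_{s,1},\dots,Y_{s,P_s}\in Z$, all uniformly and independently. The points $Y_{s,m}$ with $m\le m_s$ are the {\em pins of level $s$}.

Let $\xi_\G$ be the list of all values $\a_e(\cdot,z'_{\hat e})$, $e\in[r]$, in which each coordinate $z'_l$ is either the $l$-th coordinate of a pin of level at least $|\G|$ or, if $l\in\G$, is $z_l$. This list has at most $2^{K_{|\G|}}$ possible values, and $\xi_{\hat e}=\a_e$.

Order the proper subsets of $[r]$ by putting those without $d$ first, and then the others by increasing size. Let $\xi_{<\G}$ be the list of the $\xi_{\G'}$ with $\G'$ before $\G$. If $d\in\G$, none of these $\G'$ contains $\G$. By the chain rule,
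\begin{equation}\label{chain}
p_t(\xi^+|\xi^-)=\prod_{\G\ni d}p_t(\xi_\G|\xi_{<\G}).
\end{equation}

{\em Step 2. One factor.} Fix $\G\ni d$ and $\nu\in\{1,2\}$, and put $s=|\G|-1$. The list $\xi_\G$ does not involve the pins of level $s$. For $m\in[P_s]$, let $z^m$ agree with $z$ on $\G$ and with $Y_{s,m}$ elsewhere. Let $\chi_m$ be the list $\xi_{<\G}$ formed with $z^m$ in place of $z$ and $m-1$ in place of $m_s$.

If $m\le m_s$, each entry of $\chi_m$ coming from $\G'$ is an entry of $\xi_{\G'\cap\G}$, because $|\G'\cap\G|\le\min(s,|\G'|)$. So $\chi_m$ can be read from $(\xi_{\G'})_{\G'\subsetneq\G}$. For the values $a$ of $\xi_\G$ put
$$\kappa^m_t(a)=\max\Big(\{2^{-K_{s+1}}\}\cup\{p_{t'}(a|\chi_{m'}):t'\le t,\ m'\le m\}\Big).$$
Then $\kappa_t^{m_s}$ has the form required in (2), except for its total mass. We claim that
\begin{equation}\label{onefactor}
\PP\Big(p_{t_\nu}(\xi_\G|\xi_{<\G})>2\kappa^{m_s}_{t_\nu}(\xi_\G)\Big)\le CK_{s+1}P_s^{-1/2}.
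\end{equation}

Put $u_m=t_\nu(\cdot,z^m)$, and call $m$ {\em bad} if $p_{u_m}(\xi_\G|\chi_m)>2\kappa^{m-1}_{u_m}(\xi_\G)$. Given $m_s=m-1$, replacing $z$ by $z^m$ does not change the joint law of $z$ and the pins. Hence the left side of \eqref{onefactor} is the expected proportion of bad $m\in[P_s]$.

For bad $m$, the integer $h_m=\lfloor\log_2p_{u_m}(\xi_\G|\chi_m)\rfloor$ lies in $[-K_{s+1},0]$. If $m<m'$ are bad and $h_m=h_{m'}$, then $u_{m'}<u_m$. Indeed, otherwise $\kappa^{m'-1}_{u_{m'}}(\xi_\G)\ge2^{h_m}$, which forces $h_{m'}>h_m$. So the number of bad $m$ is at most $K_{s+1}+1$ times the length of the longest strictly decreasing subsequence of $u_1,\dots,u_{P_s}$.

Given the point of $\Omega$ and $z_\G$, the $u_m$ are independent and identically distributed. A strictly decreasing subsequence of length $n$ therefore exists with probability at most $\binom{P_s}n/n!$. The expected maximal length is thus $O(P_s^{1/2})$, which proves \eqref{onefactor}.

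{\em Step 3. Normalization.} By Lemma \ref{lem-Doob},
$$\E\sum_a\kappa_J^{m_s}(a)\le\Lambda_s:=1+P_s(1+K_{s+1}).$$
For each value of the conditioning arguments, stop $\kappa^{m_s}_t$ just before its total mass first exceeds $C_0\Lambda_s/\ep$, and divide it by this number. This defines $\kappa_{\G,t}$; it is $0$ if the mass is too large already at $t=1$. At the true arguments, stopping occurs with probability at most $\ep/C_0$.

By \eqref{chain} and \eqref{onefactor}, inequality \eqref{dom} holds with probability at least $1-\ep$ if $C_0$ is large, where $L$ is a fixed power of $K/\ep$. Finally, fix the $m_s$ and the pins so that this remains true.
\end{proof}

\subsection{Eliminating one factor}\
\medskip

Fix $\sigma\in(0,1]$. Let $\Delta(\Sigma,K)$ be the supremum of $\E|B_{\tau_1}-B_{\tau_2}|$ over all data as in Theorem \ref{thm-cyl} with pattern $\Sigma$.

\begin{prop}\label{prop-elim}
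Let $(i,d)\in\Sigma$ with $i$ maximal, and put
$$\Sigma'=\big(\Sigma\setminus\{(i,d)\}\big)\cup\{(l,d):l<i\}.$$
For $0<\ep\le1/2$ and $K'=(K/\ep)^C$,
$$\Delta(\Sigma,K)\le C\ep+K'\sigma+K'\Delta(\Sigma',K').$$
\end{prop}

\begin{proof}
We approximate the factor $\phi_{i,d}$ by randomly chosen copies of the product of the other factors.

\medskip
{\em Step 0. The filtration.} List $\J$ as $j(1)>\dots>j(J)$. Put $n_t=N_{j(t)}$, and define $t_\nu$ by $j(t_\nu)=\tau_\nu$. Put $\ell_t=2^pn_t$, where $1/\ep\le2^p<2/\ep$. Let $y\in X$ and $\w\in[0,\ell_1)$ be uniform and independent, and put $x=T_i^\w y$. Then $x$ is uniform and independent of $\w$.

Let $D_t$ be the interval of the form $[n\ell_t,(n+1)\ell_t)$ containing $\w$, and let $\F_t$ be generated by $y$ and $D_t$. Apply Lemma \ref{lem-pin} to the labels $\a_e(x,z_{\hat e})$, the times $t_1,t_2$ and the direction $d$.

The constructions below are made for each $z_{\hat d}$ and each possible value $a^-$ of $\xi^-$. They do not use $z_d$. A {\em row} is a pair $w=(z'_d,a^+)$, where $z_d'\in Z_d$ and $a^+$ is a possible value of $\xi^+$. The {\em true row} is $w^*=(z_d,\xi^+)$. Together, $a^-$ and $w$ provide labels $a_{\hat e}$ and a point $z'=(z_{\hat d},z'_d)$. For $u,v\in\Z$ put
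$$b(u)=\phi_{i,d}(a_{\hat d},z_{\hat d};T_i^uy),\qquad
\psi_{w,v}(u)=\prod_{(l,e)\in\Sigma\setminus\{(i,d)\}}\phi_{l,e}\big(a_{\hat e},z'_{\hat e};T_l^{u-v}T_i^vy\big).$$
When $a^-=\xi^-$ we have
\begin{equation}\label{Bform}
B_j(x,z)=\E_{u\in\w+[N_j]}\,b(u)\psi_{w^*,\w}(u).
\end{equation}

\medskip
{\em Step 1. Random rows.} A {\em seed} consists of independent uniform variables: $z_d'\in Z_d$, a real number $U_\G\in[0,1]$ for each $\G\ni d$, and a real {\em priority} in $[0,1]$. It determines a row by induction on $|\G|$, as follows.

Starting from $0$, lay out consecutive real intervals, indexed by the pairs $(t,a)$, of lengths
$$(\kappa_{\G,t}-\kappa_{\G,t-1})\big(a\,|\,z'_\G,(a_{\G'})_{\G'\subsetneq\G}\big).$$
Here $\kappa_{\G,0}=0$, and intervals with smaller $t$ come first. Let $(t_\G,a_\G)$ be the index of the interval containing $U_\G$. If there is none, put $t_\G=\infty$ and give $a_\G$ a fixed default value. The seed is {\em alive} at time $t$ if all $t_\G\le t$. The construction has two properties.
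\begin{itemize}
\item[(i)] Whether the seed is alive at time $t$, and if so its row, is determined by $\F_t$, $a^-$ and the seed. The probability over the seed that it is alive with row $w$ is
$$Q_t(w)=|Z_d|^{-1}\prod_{\G\ni d}\kappa_{\G,t}\big(a_\G\,|\,z'_\G,(a_{\G'})_{\G'\subsetneq\G}\big).$$
\item[(ii)] When $a^-=\xi^-$, the value $a_\G$ depends on $z$ only through $z_{\G\setminus\{d\}}$. In particular, $a_{\hat e}$ does not depend on $z_e$.
\end{itemize}

\medskip
{\em Step 2. The greedy process.} For a function $\varrho$ put
$$V_t(\varrho,w)=\Big\{v:\ [v,v+n_t]\subseteq D_t,\ \ \big|\E_{v+[n_t]}\,\varrho\,\psi_{w,v}\big|>\ep\Big\}.$$
Call $w$ {\em active} for $\varrho$ at time $t$ if $|V_t(\varrho,w)|\ge\rho\ell_t$, where $\rho=\ep\,2^{-K-2^rL}$.

Take $M$ seeds, and offsets $\theta_{t,s,g}$ uniform in $[0,\ell_t)$ for $t\in[J]$ and $s,g\in\N$. They are independent of each other and of $(y,\w,z)$. Put $v_{t,s,g}=\min D_t+\theta_{t,s,g}$.

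Start with $\varrho=b$. At time $t$, as long as some seed is alive and has an active row, take the one of least priority, with row $w$ say. If this is the $s$-th update, let $v_s$ be the first of $v_{t,s,1},v_{t,s,2},\dots$ that lies in $V_t(\varrho,w)$. Subtract from $\varrho$ the function
$$\pm\ep\,\psi_{w,v_s}1_{v_s+[n_t]},$$
with the sign of the correlation. This lowers $\sum_{D_t}\varrho^2$ by at least $\ep^2n_t$. With the usual resets, we obtain an $(\ep^3/2)$-greedy process for each fixed $a^-$. Let $\varrho_t$ be the function at the end of time $t$.

Let $U$ be the number of updates for $a^-=\xi^-$. There are at most $2^{2^rL}$ values of $a^-$. So Lemma \ref{lem-greedy} and a union bound give
\begin{equation}\label{U0}
\E\,U\le U_0:=C\ep^{-3}L,\qquad\text{whatever the value of }M.
\end{equation}

\medskip
{\em Step 3. The true row is rarely active.} Take $a^-=\xi^-$. For a row $w=(z_d',a^+)$, let $t(w)$ be the first time at which $w$ is active for $\varrho_t$ and
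$$p_t(a^+|\xi^-)\le L|Z_d|Q_t(w),$$
where $p_t$ is computed at $z'$. This is a stopping time for the filtration generated by $\F_t$, $\xi^-$, the seeds and the offsets. Therefore
$$\PP\big(t(w^*)<\infty\big)=\frac1{|Z_d|}\,\E\sum_{w:\,t(w)<\infty}p_{t(w)}(a^+|\xi^-)\le L\,\E\sum_{w:\,t(w)<\infty}Q_{t(w)}(w).$$

By (i), the last expectation is at most the probability that an additional independent seed is, at some time $t$, alive with a row active for $\varrho_t$. In that event the process run with all $M+1$ seeds uses the additional seed, since the two processes agree until it is used. By symmetry of the seeds and \eqref{U0}, this has probability at most $U_0/(M+1)$.

Take $M=\lceil LU_0/\ep\rceil$. Together with \eqref{dom}, this shows that with probability at least $1-2\ep$ the true row is inactive for $\varrho_t$ at both $t=t_1$ and $t=t_2$.

\medskip
{\em Step 4. Further exceptional events.} Put
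$$s_0=\lceil U_0/\ep\rceil,\qquad g_0=\lceil s_0/(\ep\rho)\rceil,\qquad h=\lceil\log_2(Js_0g_0/\ep)\rceil .$$
We discard the exceptional event of Step 3 and the following events.
\begin{itemize}
\item[(a)] For some $t$, $a^-$ and $a^+$, the row $w=(z_d,a^+)$ is inactive for $\varrho_t$ but $\w\in V_t(\varrho_t,w)$. For each triple, this set does not depend on the position of $\w$ in $D_t$. So the total probability is at most $2^{K+2^rL}\rho=\ep$.
\item[(b)] $[\w,\w+n_{t_\nu}]\not\subseteq D_{t_\nu}$ for $\nu=1$ or $2$. Since $t_\nu$ is independent of $\w$, the probability is at most $2\ep$.
\item[(c)] $U>s_0$, or one of the first $s_0$ updates needs more than $g_0$ trials to find $v_s$. By Markov's inequality the probability is at most $2\ep$.
\item[(d)] For some $s\le s_0$, $g\le g_0$ and $t$ with $n_t\ge2^h$, one of the points $v_{t,s,g}$ and $v_{t,s,g}+n_t$ is within $2^{-h}n_t$ of $\w$. The probability is at most $6Js_0g_02^{-h}\le6\ep$.
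\item[(e)] An update occurs at a time $t$ for which $j(t)$ is within $h$ of $W(x,z)$. The update times do not depend on $z_d$. So the probability is at most $(2h+1)\sigma U_0$.
\end{itemize}

Suppose that none of these occurs and that $\tau_1\ne\tau_2$. By (e), $\varrho_{t_1}=\varrho_{t_2}=:\varrho$. By Step 3, (a) and (b),
$$\big|\E_{\w+[n_{t_\nu}]}\,\varrho\,\psi_{w^*,\w}\big|\le\ep\qquad(\nu=1,2).$$
The function $b-\varrho$ is the sum of the terms subtracted since the last reset. By (e), each was created at a time $t$ with $n_t\ge2^h\max(n_{t_1},n_{t_2})$. By (c) and (d), its indicator factor is constant on $\w+[\max(n_{t_1},n_{t_2})]$. Hence \eqref{Bform} gives
\begin{equation}\label{expand}
|B_{\tau_1}-B_{\tau_2}|\le2\ep+\sum_{s\le s_0}\sum_{m\le M}\big|B^{s,m}_{\tau_1}-B^{s,m}_{\tau_2}\big|,
\end{equation}
where
$$B_j^{s,m}=\E_{u\in\w+[N_j]}\,\psi_{w^*,\w}(u)\,\psi_{w^m,v_s}(u)$$
and $w^m$ is the row of the $m$-th seed. To define $B^{s,m}$ everywhere, put $v_s=v_{1,s,1}$ if the $s$-th update does not exist or needs more than $g_0$ trials.

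\medskip
{\em Step 5. The new averages.} Fix $\w$, the seeds and the offsets. Then $x$ is still uniform. We check that $B^{s,m}$ is a cylinder average of pattern $\Sigma'$. Write $u=\w+n$.

The factor $\psi_{w^*,\w}$ is the product of the original factors other than $\phi_{i,d}$. In $\psi_{w^m,v_s}$, the factor with index $(l,e)$ is
$$\phi_{l,e}\big(a_{\hat e},z'_{\hat e}\,;\,(T_iT_l^{-1})^{v_s-\w}\,T_l^nx\big).$$
If $l=i$, then $e\ne d$ and $v_s$ disappears. By (ii) the factor does not depend on $z_e$. We merge it with the original factor $(i,e)$, using the label $(\a_e,a_{\hat e})$.

If $l<i$, the factor does not depend on $z_d$, and we merge it into the factor $(l,d)$. Its label consists of $\a_d$, the $a_{\hat e}$, and the pair $(t,g)\in[J]\times[g_0]$ for which $v_s=v_{t,s,g}$. This pair determines $v_s-\w$, since $\w$ and the offsets are fixed.

The complexity of $B^{s,m}$ is therefore at most $(r+1)K+\log_2(Jg_0)$. This number, and each of $U_0,h,s_0,M$, is at most $(K/\ep)^C$. Taking expectations in \eqref{expand} completes the proof.
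\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cyl}]
We may assume $\sigma\le1$. Passing from $\Sigma$ to $\Sigma'$ removes a pair with maximal first coordinate and adds only pairs with smaller first coordinate. After at most $kr$ steps the pattern is empty, and $\Delta(\emptyset,K)=0$.

Suppose that $\Delta(\Sigma',K)\le CK^C\sigma^{\gamma'}$ for all $K$, with $0<\gamma'\le1$. Then Proposition \ref{prop-elim} gives $\Delta(\Sigma,K)\le C\ep+(K/\ep)^{C'}\sigma^{\gamma'}$ for some constant $C'$. Take $\ep=\frac12\sigma^{\gamma'/(C'+1)}$.
\end{proof}

\section{Structured functions and uniform functions}\label{sec-two}

In this section and the next we fix distinct non-zero integers $c_1,\dots,c_k$ and $q\in\N$. Constants may depend on them, and $R$ is always larger than a suitable constant $R_0$. For $h_1,\dots,h_k:\Z\to\R$ put
$$A_j(x)=A_j(h_1,\dots,h_k)(x)=\E_{n\in[N_j]}\prod_{i=1}^kh_i(x+c_in).$$
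Let $\gamma\in(0,1]$ be admissible in Theorem \ref{thm-cyl} for both $r=k$ and $r=k+1$. Put
$$\beta=\gamma/8,\qquad\delta=10^{-k}\beta/2 .$$

\begin{de}
Let $\KK$ be the set of $g:\Z\to\R$ such that the function $g(z_1+\dots+z_{k+1})$ on $\Z^{k+1}$ is a finite convex combination of products $\prod_{d=1}^{k+1}\phi_d(z_{\hat d})$ with $|\phi_d|\le1$. A function $h$ is {\em $R$-uniform} on an interval $L$ if $|\E_Lhg|\le R^{-\delta}$ for every $g\in R\KK$ with $|g|\le1$ on $L$.
\end{de}

The set $\KK$ is convex and symmetric, and its elements are bounded by $1$.

\subsection{Structured functions need few scales}

\begin{prop}\label{prop-str}
There is a constant $C_1$ with the following property. Let $0<\ep\le1/4$, let $g_1,\dots,g_k\in\ep^{-1}\KK$, and let $I$ be a finite interval. Then $\{j\ge0:N_j\le|I|\}$ can be partitioned into at most $\ep^{-C_1}$ intervals so that, for all but at most $\ep|I|$ points $u\in I$, the sequence $A_j(g_1,\dots,g_k)(u)$ oscillates by at most $\ep$ on each of them.
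\end{prop}

\begin{proof}
If $|I|\le\ep^{-C_1}$, use singletons. By descending induction we may therefore assume that $|I|>\ep^{-C_1}$ and that the statement holds for $\ep^2$. Let $\J=\{j_1<j_2<\dots\}$ be the set of left endpoints of the partition for $\ep^2$. Put $\sigma=2\ep^{C_1}$.

We divide $\J$ into consecutive groups, and {\em mark} points of $I$ along the way. Start a group at $j_s$. Extend it to the largest $j_t$ such that fewer than $\sigma|I|$ unmarked points have oscillation greater than $\ep/2$ on $\{j_s,\dots,j_t\}$. Mark these points. If $j_{t+1}$ exists, mark further unmarked points with oscillation greater than $\ep/2$ on $\{j_s,\dots,j_{t+1}\}$, until $\lceil\sigma|I|\rceil$ points have been marked for this group. Then start the next group at $j_{t+1}$. There are at most $1+1/\sigma\le\ep^{-C_1}$ groups.

For each marked $u$, choose $\tau_1(u),\tau_2(u)$ in its extended group with $|A_{\tau_1}(u)-A_{\tau_2}(u)|>\ep/2$. For all other $u\in\Z$ put $\tau_1(u)=\tau_2(u)=j_1$. Any integer $j$ lies in the convex hull of at most two extended groups. So it lies between distinct $\tau_1(u),\tau_2(u)$ for at most $4\sigma|I|$ points $u$.

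Now put $u=x+z_1+\dots+z_{k+1}$ with $z\in[\,|I|\,]^{k+1}$. As functions of $(x,z)$, the maps $\tau_1,\tau_2$ form a $4\sigma$-spread pair. Apply the definition of $\KK$ to $g_i$ at the point $(z_1+x+c_in,z_2,\dots,z_{k+1})$. It shows that $\ep^kA_j(u)$ is a convex combination of cylinder averages with constant labels, with coefficients independent of $j$. By Remark \ref{rem-Z}, the number of marked points is at most
$$C\ep^{-k-1}\big(2C_1\log_2(1/\ep)\big)^C\sigma^\gamma|I| .$$
This is at most $\ep|I|/2$ if $C_1$ is large enough.

Merge the intervals of the partition for $\ep^2$ according to the groups. Outside the marked points and the $\ep^2|I|$ earlier exceptions, the oscillation on a merged interval is at most $\ep/2+2\ep^2\le\ep$.
\end{proof}

\subsection{Uniform functions at one scale}\
\medskip

Put $\ell_0=4q\max_i|c_i|$.

\begin{lem}\label{lem-single}
There is a constant $C_2\ge1$ with the following property. Let $|h_1|,\dots,|h_k|\le1$. Suppose that some $h_i$ vanishes outside a union of disjoint intervals of length at most $\ell$, on each of which it is $R$-uniform. If $\ell\le2^j\ell_0$, then every interval of length $\ell$ contains at most $C_2\ell/R$ points with $|A_j|>C_2R^{-\delta}$.
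\end{lem}

\begin{proof}
Let $E$ be the set of points of such an interval where $A_j>C_2R^{-\delta}$; negative values are treated in the same way. Suppose that $|E|>C_2\ell/(2R)$. We have $\E_EA_j=N_j^{-1}\sum_yh_i(y)D(y)$, where
$$D(y)=\frac1{|E|}\sum_{n\in[N_j]}1_E(y-c_in)\prod_{l\ne i}h_l\big(y+(c_l-c_i)n\big).$$
The function $D$ is bounded by $1$ and is supported on an interval of length $O(N_j)$.

Let $L$ be one of the given intervals. For $y\in L$, only $n$ in an interval $I_L\subseteq[N_j]$ of length at most $2\ell$ contribute. The arguments of the $k$ factors then range over intervals of length $O(\ell)$. Choose a prime $P=O(\ell)$ larger than all these lengths and than $2\max_l|c_l|$. Restrict each factor to its interval and extend it with period $P$. On $L$ we obtain
$$D(y)=\frac P{|E|}\,\E_{n\in\Z/P\Z}\,F_{k+1}(n)\prod_{d=1}^kF_d(y+e_dn),$$
where $|F_d|\le1$, $F_{k+1}$ is the indicator of $I_L$ modulo $P$, and $e_d\not\equiv0\pmod P$.

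Put $y=z_1+\dots+z_{k+1}$ and substitute $n\mapsto n-\sum_{d\le k}z_d/e_d$. For each $d\le k+1$, the factor $F_d$ becomes independent of $z_d$. So $D$ agrees on $L$ with an element of $(P/|E|)\KK$, which lies in $R\KK$ if $C_2$ is large. Thus $|\sum_Lh_iD|\le R^{-\delta}|L|$. Summing over the intervals $L$ that meet the support of $D$ gives $\E_EA_j\le CR^{-\delta}$. This is a contradiction if $C_2$ is large.
\end{proof}

\subsection{Uniform functions at few scales}\
\medskip

A {\em block of level $j\ge0$} is an interval $Q=[n2^j\ell_0,(n+1)2^j\ell_0)$. Its middle half is denoted by $Q^\circ$. For $x\in Q^\circ$ put $A_Q(x)=A_j(x)$. This depends only on the values of the functions on $Q$.

Let $\LL$ be a partition of a block $Q_0$ into blocks, and let $\J$ be a set of levels. Let $M_{\LL,\J}(x)$ be the maximum of $|A_Q(x)|$ over the blocks $Q\subseteq Q_0$ that contain a member of $\LL$, have level in $\J$, and satisfy $x\in Q^\circ$. An empty maximum is $0$. When all levels are allowed we write $M_\LL$.

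\begin{prop}\label{prop-few}
Let $|h_1|,\dots,|h_k|\le1$, and suppose that some $h_i$ is $R$-uniform on every member of $\LL$. If $K\ge2$ and $|\J|\le2^K$, then $M_{\LL,\J}\le CKR^{-\delta}$ outside a set of size $CK^CR^{-3\beta}|Q_0|$.
\end{prop}

\begin{proof}
Put $\theta=C_2R^{-\delta}$.

\medskip
{\em Step 1. A common lower scale.} Suppose that $h_i$ satisfies the hypothesis of Lemma \ref{lem-single} with $\ell=2^{j_0}\ell_0$. Let $Q$ be a block of level at least $j_0$, and let $\J'$ consist of the elements of $\J$ between $j_0$ and the level of $Q$. We claim that
\begin{equation}\label{core}
\big|\{u\in Q:\max_{j\in\J'}|A_j(u)|>3\theta\}\big|\le CK^CR^{\delta-4\beta}|Q|.
\end{equation}

If $\ell<R^{1/2}$, the set is empty by Lemma \ref{lem-single}. Otherwise, remove from it the at most $C_2|Q|/R$ points where $|A_{\max\J'}|>\theta$, and call the remaining set $E$. For $u\in E$ choose $\tau_1(u)\in\J'$ with $|A_{\tau_1}(u)|>3\theta$. Let $\tau_2(u)$ be the first element of $\J'$ after $\tau_1(u)$ with $|A_{\tau_2}(u)|\le\theta$. For $u\notin E$ take $\tau_1(u)=\tau_2(u)$.

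Put $H=\lceil\ell R^{-1/2}\rceil$ and $u=x-\sum_dc_dz_d$, with $z\in[H]^k$. When only $z_d$ varies, $u$ takes $H$ distinct values in an interval of length $\ell$. By Lemma \ref{lem-single}, for each $j'\in\J'$ a proportion at most $C_2R^{-1/2}$ of them have $|A_{j'}(u)|>\theta$. If $u\in E$ and $\tau_1(u)\le j\le\tau_2(u)$, then $|A_{j'}(u)|>\theta$ for one of the two largest $j'\le j$ in $\J'$. So the pair is $2C_2R^{-1/2}$-spread.

The family
$$B_j(x,z)=\E_{n\in[N_j]}\prod_{l=1}^kh_l\Big(x+c_ln+\sum_d(c_l-c_d)z_d\Big)$$
is a cylinder average, because its $l$-th factor does not depend on $z_l$. It is obtained from $A_j(u)$ by shifting $n$ by $\sum_dz_d$. Hence
$$|B_j(x,z)-A_j(u)|\le2kH/N_j\le\theta/2 .$$
So $|B_{\tau_1}-B_{\tau_2}|\ge\theta$ whenever $u\in E$. Remark \ref{rem-Z} gives $\theta|E|\le CK^CR^{-\gamma/2}|Q|$, which proves \eqref{core}.

\medskip
{\em Step 2. The general case.} Write $\J=\{j_1<\dots<j_J\}$. The {\em rank} of $L\in\LL$ is the least $t$ such that $L$ has level at most $j_t$; members without a rank play no role. For each dyadic interval $V=(n2^s,(n+1)2^s]\subseteq[J]$, let $E_V$ be the union of the members with rank in $V$. Then $\sum_V|E_V|\le(K+1)|Q_0|$. Let $A^V$ denote the averages with $h_i$ replaced by $h_i1_{E_V}$.

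Suppose that a block $Q$ of level $j_t$ contains a member of $\LL$. Then it is a union of members of rank at most $t$. The set $[t]$ is a disjoint union of at most $K+1$ dyadic intervals $V$, and $A_Q$ is the sum of the corresponding $A_Q^V$. For each of these, $Q$ has level at least $j_{\max V}$.

Fix $V$. If $|E_V\cap Q|\le R^{-\delta}|Q|$, then $|A_Q^V|\le CR^{-\delta}$. Otherwise $Q$ lies in a maximal sub-block of $Q_0$ in which $E_V$ has density greater than $R^{-\delta}$. These maximal blocks have total size at most $R^\delta|E_V|$. Apply \eqref{core} to $A^V$ in each of them that has level at least $j_0=j_{\max V}$. We find that all the relevant $|A^V_Q|$ are at most $CR^{-\delta}$ outside a set of size $CK^CR^{2\delta-4\beta}|E_V|$. Sum over $V$ and use $2\delta\le\beta$.
\end{proof}

\section{A maximal inequality}\label{sec-max}

We now remove the dependence on the number of scales.

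\begin{thm}\label{thm-max}
Let $R\ge R_0$, and let $\LL$ be a partition of a block $Q_0$ into blocks. Let $|h_1|,\dots,|h_k|\le1$, and suppose that one of these functions is $R$-uniform on every member of $\LL$. Then
$$\big|\{x\in Q_0:M_\LL(x)>R^{-3\delta/4}\}\big|\le R^{-\beta}|Q_0|.$$
\end{thm}

\begin{proof}
We prove by induction on $n$ that the theorem holds whenever the sub-blocks of $Q_0$ have at most $R^{10^n}$ levels. For $n=0$ this is Proposition \ref{prop-few} with $K=\log_2R$. In the inductive step we may use the theorem on any sub-block of $Q_0$ with any parameter $R'\ge R^{10}$. For $i\in[k]$ put
$$R_i=R^{10^i},\qquad\eta_i=R_i^{-\delta/2}.$$

\medskip
{\em Step 1. Structured approximations.} For each $i$, run the following $\eta_i^2$-greedy process for $h_i$ along the blocks containing a uniform point of $Q_0$. At a block $Q$, as long as there is $g\in R_i\KK$ with $|g|\le1$ on $Q$ and $\E_Q\varrho g>\eta_i$, replace $\varrho$ by $\varrho-\eta_ig$. Make these choices deterministically.

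Let $g_{i,Q}=h_i-\varrho$ when the work at $Q$ is finished. Because of the resets, this is a sum of at most $2\eta_i^{-2}$ terms. Hence
$$|g_{i,Q}|\le2/\eta_i\ \text{ on }Q,\qquad g_{i,Q}\in R_k^2\KK .$$
Moreover, $\frac{\eta_i}3(h_i-g_{i,Q})$ is bounded by $1$ on $Q$ and is $R_i$-uniform there.

Call a block a {\em top} if it is $Q_0$, or if an update for some $i$ occurs at it or at its sibling. By Lemma \ref{lem-greedy},
\begin{equation}\label{tops}
\sum_{Q'\text{ a top}}|Q'|\le C\eta_k^{-2}|Q_0|=CR^{\beta/2}|Q_0|.
\end{equation}
For a top $Q'$, let $\mathcal T(Q')$ be the family of blocks for which $Q'$ is the smallest top containing them. Its minimal members form a partition $\LL'$ of $Q'$, and $\mathcal T(Q')$ consists of the sub-blocks of $Q'$ that contain a member of $\LL'$. On $\mathcal T(Q')$, each $g_{i,Q}$ equals $g_i:=g_{i,Q'}$.

By \eqref{tops}, it suffices to prove the following for each top $Q'$:

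\smallskip
\noindent$(*)$ {\em Outside a set of size $R^{-2\beta}|Q'|$, we have $|A_Q(x)|\le R^{-3\delta/4}$ whenever $Q\in\mathcal T(Q')$ contains a member of $\LL$ and $x\in Q^\circ$.}
\smallskip

We may assume that $Q'$ contains a member of $\LL$, so that $\LL$ restricts to a partition of $Q'$. Write $\mathbf h=(h_1,\dots,h_k)$ and $\mathbf g=(g_1,\dots,g_k)$.

\medskip
{\em Step 2. Comparing $\mathbf h$ and $\mathbf g$.} We have
$$A_Q(\mathbf h)-A_Q(\mathbf g)=\sum_{i=1}^kA_Q(g_1,\dots,g_{i-1},h_i-g_i,h_{i+1},\dots,h_k).$$
In the $i$-th term, multiply the $l$-th function by $\frac{\eta_l}31_{Q'}$ for each $l\le i$. Apply the induction hypothesis on $Q'$ with the partition $\LL'$ and the parameter $R_i$. Outside a set of size $R_i^{-\beta}|Q'|$, the $i$-th term is at most
$$3^k(\eta_1\cdots\eta_i)^{-1}R_i^{-3\delta/4}\le3^kR_i^{5\delta/9-3\delta/4}\le R^{-\delta}/k .$$
Thus, outside a set of size $kR^{-10\beta}|Q'|$,
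\begin{equation}\label{compare}
|A_Q(\mathbf h)(x)-A_Q(\mathbf g)(x)|\le R^{-\delta}\qquad\text{for all }Q\in\mathcal T(Q')\text{ with }x\in Q^\circ .
\end{equation}

\medskip
{\em Step 3. Reduction to few levels.} Apply Proposition \ref{prop-str} to $\mathbf g$ on $Q'$ with $\ep=R_k^{-2}$. This divides the levels of the sub-blocks of $Q'$ into at most $R^{C_3}$ intervals, for a constant $C_3$. Outside a set of size $\ep|Q'|$, the sequence $A_j(\mathbf g)(x)$ oscillates by at most $\ep$ on each of them.

Put $s=\lceil(C_3+1)\log_2R\rceil$. Let $\J$ consist of the $s$ largest levels of each interval, or of the whole interval if it is shorter. Then $\log_2|\J|\le C\log R$.

A point lies outside the middle halves of its blocks at $s$ given consecutive levels only if $s+1$ consecutive binary digits of its position are equal. This holds for a proportion $2^{-s}$ of the points. So, outside a set of size $|Q'|/R$, each interval with at least $s$ levels contains a level in $\J$ at which $x$ lies in the middle half of its block.

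Finally, by Proposition \ref{prop-few} on $Q'$, we have $M_{\LL,\J}\le CR^{-\delta}\log R$ outside a set of size $C(\log R)^CR^{-3\beta}|Q'|$. The exceptional sets of Steps 2 and 3 have total size at most $R^{-2\beta}|Q'|$.

Let $x$ lie outside them, and let $Q$ be as in $(*)$. There is a block $\tilde Q$ with $Q\subseteq\tilde Q\subseteq Q'$ and $x\in\tilde Q^\circ$, whose level lies in $\J$ and in the same interval as the level of $Q$. Indeed, if the level of $Q$ is in $\J$ we take $\tilde Q=Q$, and otherwise we use the level just found. The block $\tilde Q$ belongs to $\mathcal T(Q')$ and contains a member of $\LL$. Using \eqref{compare} at both $Q$ and $\tilde Q$,
$$|A_Q(\mathbf h)(x)|\le|A_{\tilde Q}(\mathbf h)(x)|+2R^{-\delta}+\ep\le CR^{-\delta}\log R\le R^{-3\delta/4}.$$
This proves $(*)$ and the theorem.
\end{proof}

\section{Convergence theorems}\label{sec-conv}

\subsection{Linear iterates}

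\begin{thm}\label{thm-linear}
Let $(X,\X,\mu,T)$ be a m.p.s., let $c_1,\dots,c_m\in\Z$, and let $f_1,\dots,f_m\in L^\infty(X,\mu)$. There is a set $X_0$ of full measure such that
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N\psi(n)f_1(T^{c_1n}x)\cdots f_m(T^{c_mn}x)$$
exists for every $x\in X_0$ and every nilsequence $\psi$.
\end{thm}

\begin{proof}
We may assume that the $c_i$ are distinct and non-zero, and we put $k=m$. By Theorem \ref{thm-weights} it suffices to treat $\psi=1$. By the ergodic decomposition we may assume that $T$ is ergodic.

If every $f_i$ is $\ZZ_k$-measurable, convergence follows from Theorems \ref{thm-CFH} and \ref{thm-B}, since nilsequences have Ces\`aro limits. By multilinearity, it remains to show that
$$\mathcal S_N(x)=\E_{n\in[N]}\prod_{l=1}^kf_l(T^{c_ln}x)\longrightarrow0\quad\text{a.e.}$$
when the $f_l$ are real, $|f_l|\le1$, and $\HK f_i\HK_{k+1}=0$ for some $i$. Fix $q\in\N$ and put $h_l^x(y)=f_l(T^yx)$.

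\medskip
{\em Step 1. Uniformity on long intervals.} Let $|h|\le1$, $g\in\KK$ and $H\in\N$, and let $L$ be an interval. In $\E_Lhg$, replace the variable $y$ by $y+z_1+\dots+z_k$ with $z\in[H]^k$, and expand $g$ with $z_{k+1}=y$. Applying the Cauchy--Schwarz inequality in $z_1,\dots,z_k$ gives
$$|\E_Lhg|\le\frac{2kH}{|L|}+\Big(\E_{z^0,z^1\in[H]^k}\Big|\E_{y\in L}\prod_{\ep\in\{0,1\}^k}h\big(y+z_1^{\ep_1}+\dots+z_k^{\ep_k}\big)\Big|\Big)^{2^{-k}}.$$
Take $h=h_i^x$, and let first $|L|$ and then $H$ tend to infinity. The ergodic theorem and \eqref{seminorm} show that
$$\int_X\sup_{g\in\KK}|\E_Lh_i^xg|\,d\mu(x)\to0\qquad\text{as }|L|\to\infty .$$
So for each $R\ge R_0$ there is $j_0$ such that, on each block of level $j_0$, the function $h_i^x$ is $R$-uniform with probability at least $1-1/R$.

\medskip
{\em Step 2. Transference.} Let $Q_0$ be a block of level $j_1>j_0$, and let $\LL$ be its partition into blocks of level $j_0$. Let $E_x$ be the union of the members of $\LL$ on which $h_i^x$ is not $R$-uniform. Then $\int|E_x|\,d\mu\le|Q_0|/R$.

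Setting $h_i^x$ equal to $0$ on $E_x$ changes $A_Q$ by at most $C|E_x\cap Q|/|Q|$. The blocks in which $E_x$ has density greater than $R^{-\delta}$ cover at most $R^\delta|E_x|$ points. Hence Theorem \ref{thm-max} gives, for the maximal function $M^x_\LL$ of $h^x_1,\dots,h_k^x$,
$$\int_X\big|\{y\in Q_0:M_\LL^x(y)>2R^{-3\delta/4}\}\big|\,d\mu(x)\le2R^{-\beta}|Q_0|.$$

Let $F$ be the set of $x$ such that $|\mathcal S_{N_j}(x)|>2R^{-3\delta/4}$ for some $j\in[j_0,j_1]$, and let $j(x)$ be the least such $j$. A point $y$ is counted above if $T^yx\in F$ and $y$ lies in the middle half of its block of level $j(T^yx)$. Since $T$ preserves $\mu$, the integral is at least $\mu(F)|Q_0|/2$. So $\mu(F)\le4R^{-\beta}$.

Letting $j_1\to\infty$ and then $R\to\infty$, we get $\mathcal S_{q2^j}\to0$ almost everywhere, for every $q$. Finally, fix $p\in\N$. Every $N\ge2^p$ satisfies $q2^j\le N<(q+1)2^j$ for some $j\ge0$ and $2^p\le q<2^{p+1}$. Then $|\mathcal S_N-\mathcal S_{q2^j}|\le2^{1-p}$. As $p$ is arbitrary, $\mathcal S_N\to0$ almost everywhere.
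\end{proof}

\subsection{Averages without commutativity}

\begin{de}\label{de-good}
Let $(X,\X,\mu,S)$ be a m.p.s., and let $\A=\{p_1,\dots,p_d\}$ be a family of integral polynomials of degree at least $2$. An increasing sequence $(M_t)$ of positive integers is {\em good} for $(S,\A)$ if, for all $l\ge0$ and all $g_{j,h}\in L^\infty(X,\mu)$, the averages
$$\E_{n\in[M_t]}\prod_{j=1}^d\prod_{h=0}^lg_{j,h}(S^{p_j(n+h)}x)$$
converge almost everywhere as $t\to\infty$.
\end{de}

\begin{thm}\label{thm-mixed}
Let $T$ and $S$ be invertible measure preserving transformations of $(X,\X,\mu)$, where $T$ has zero entropy. Let $c_1,\dots,c_m\in\Z$, let $\A$ be as above, and let $f_i,g_j\in L^\infty(X,\mu)$. There is $F\in L^\infty(X,\mu)$ such that, for every sequence $(M_t)$ that is good for $(S,\A)$,
$$\lim_{t\to\infty}\frac1{M_t}\sum_{n=1}^{M_t}\prod_{i=1}^mf_i(T^{c_in}x)\prod_{j=1}^dg_j(S^{p_j(n)}x)=F(x)\qquad\text{for a.e. }x.$$
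\end{thm}

\begin{proof}
We may assume that the functions are real. After merging terms, we may also assume that no two $p_j$ differ by a constant. Put
$$a_n(x)=\prod_if_i(T^{c_in}x),\qquad b_n(x)=\prod_jg_j(S^{p_j(n)}x).$$

Suppose first that all $g_j$ are $\ZZ_\infty(S)$-measurable. Then the averages converge almost everywhere along all lengths. Indeed, by Theorems \ref{thm-CFH} and \ref{thm-B} we may assume that $(b_n(x))$ is a nilsequence for a.e.\ $x$, and then Theorem \ref{thm-linear} applies. In general, let $F$ be the limit obtained by replacing each $g_j$ with $\E(g_j|\ZZ_\infty(S))$.

It remains to show that the limit along a good sequence is $0$ when some $g_j$, say $g_1$, satisfies $\E(g_1|\ZZ_\infty(S))=0$. Since $\deg p_j\ge2$, the polynomial $p_j(n+h)-p_1(n)$ is constant for at most one $h$. Choose $H\ge1$ larger than all such $h$. By Theorem \ref{thm-L} and goodness, for a.e.\ $x$,
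\begin{equation}\label{corr}
\lim_{t\to\infty}\E_{n\in[M_t]}\,b_n(x)b_{n+h_1}(x)\cdots b_{n+h_s}(x)=0\qquad(s\ge0,\ h_1,\dots,h_s\ge H).
\end{equation}
Also, for a.e.\ $x$, each sequence $(f_i(T^{c_in}x))_n$ is generic for a stationary process of zero entropy.

Fix $x$ with both properties. Every subsequence of $(M_t)$ has a further subsequence along which $(a_n(x),b_n(x))_n$ is generic for a stationary process $(a_n,b_n)$. The process $(a_n)$ is a factor of a joining of zero entropy processes, so it has zero entropy. By \eqref{corr} and the Stone--Weierstrass theorem, $\E(b_0\,|\,b_h,\ h\ge H)=0$. Lemma \ref{lem-Pinsker} gives $\E(a_0b_0)=0$. Hence $\E_{n\in[M_t]}a_n(x)b_n(x)\to0$.
\end{proof}

\begin{cor}\label{cor}
Let $(X,\X,\mu,S)$ be a m.p.s.
\begin{enumerate}
\item For each $\A$, every increasing sequence has a subsequence that is good for $(S,\A)$. In particular, the averages \eqref{mixed} converge in $L^2$ for every $T$ of zero entropy.
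\item The averages \eqref{mixed} converge almost everywhere for all $T$ of zero entropy and all choices of $c_i,\A,f_i,g_j$ if and only if the averages $\E_{n\in[N]}\prod_jg_j(S^{p_j(n)}x)$ converge almost everywhere for all $\A$ and $g_j$.
\item The statements in {\rm(2)} hold if the Pinsker factor of $S$ equals $\ZZ_\infty(S)$. In particular, they hold for K-systems, pro-nilsystems, and products of the two.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Fix a countable family of functions bounded by $1$ that is $L^2$-dense in the unit ball of $L^\infty$. By Theorem \ref{thm-L} and a diagonal argument, some subsequence gives almost everywhere convergence in Definition \ref{de-good} for all $g_{j,h}$ in this family. By Theorem \ref{thm-B} that subsequence is good. So, by Theorem \ref{thm-mixed} and bounded convergence, every subsequence of the averages \eqref{mixed} has a further subsequence converging to $F$ in $L^2$.

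(2) For one direction take $f_i=1$. For the other, the hypothesis applied to the polynomials $p_j(n+h)$ says that the sequence of all lengths is good. Now use Theorem \ref{thm-mixed}.

(3) Polynomial multiple averages converge almost everywhere on $\ZZ_\infty(S)$, by Theorems \ref{thm-CFH} and \ref{thm-B}. Apply Theorem \ref{thm-DL}.
\end{proof}

\section{Questions}\label{sec-ques}

The following question is left open. By Corollary \ref{cor}(2), it is equivalent to almost everywhere convergence of \eqref{mixed} in full generality. By \cite[Section 8]{HSY}, it is also what is missing in Problem 1 of \cite{Fr} on the uniqueness of Furstenberg systems.

\begin{ques}
Is the sequence of all lengths good for every pair $(S,\A)$?
\end{ques}

Our argument does not reach this. In Step 1 of Proposition \ref{prop-few}, a shift of $x$ is compensated in one factor by a shift of $n$, and this is possible only for linear iterates.

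Theorem \ref{thm-cyl} holds for arbitrary commuting transformations, whereas Sections \ref{sec-two} and \ref{sec-max} concern powers of a single one. This suggests the next question.

\begin{ques}
Can Theorem \ref{thm-cyl} be used to prove almost everywhere convergence of $\E_{n\in[N]}f_1(T_1^nx)\cdots f_m(T_m^nx)$ for commuting $T_1,\dots,T_m$?
\end{ques}

\end{document}
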